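# The sharp Fiala–Huber inequality in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g=e^{2u}|dx|^2$ be a normal metric on $\mathbb R^n$, $n\ge3$, and let $a<1$ be the normalized integral of the positive part of its $Q$-curvature. We prove that the isoperimetric ratio of every bounded set is at least $1-a$ times that of a Euclidean ball. The $Q$-curvature may change sign, its negative part does not enter the constant, and the constant is optimal. We determine the equality cases and extend the inequality to curvature measures whose negative part may have infinite mass. We also prove Willmore and filling inequalities in higher codimension.

## 1. Introduction

Write $s_m=|\mathbb S^m|$ and $c_n=\frac14(n-1)!\,s_n$, and let $\omega_m$ be the volume of the unit ball in $\mathbb R^m$. The $Q$-curvature of a smooth metric $g=e^{2u}|dx|^2$ on $\mathbb R^n$ is given by $(-\Delta)^{n/2}u=2Qe^{nu}$. The metric is *normal* if $Q\in L^1(dv_g)$ and

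$$u(x)=\frac1{c_n}\int_{\mathbb R^n}\log\frac{|y|}{|x-y|}\,Q(y)\,dv_g(y)+C. \tag{1}$$

We use only this representation, with $Q$ locally bounded, so $n$ may be even or odd. Put

$$a=\frac1{c_n}\int Q^+dv_g,\qquad b=\frac1{c_n}\int Q^-dv_g .$$

For a bounded set $\Omega$ of finite perimeter, with reduced boundary $\partial^*\Omega$, let

$$|\Omega|_g=\int_\Omega e^{nu}dx,\qquad |\partial\Omega|_g=\int_{\partial^*\Omega}e^{(n-1)u}d\mathcal H^{n-1},\qquad I_g(\Omega)=\frac{|\partial\Omega|_g^{n/(n-1)}}{n\,s_{n-1}^{1/(n-1)}\,|\Omega|_g}.$$

Balls in the Euclidean metric have $I_g=1$. Sets are identified up to Lebesgue null sets.

### 1.1. Previous results

For $n=2$, the inequality of Fiala and Huber [Fia, Hub] states that $I_g(\Omega)\ge1-a$. The following is known for complete normal metrics in higher dimensions.

* Chang, Qing and Yang [CQY] showed that $I_g(B_R)\to1-a+b$ as $R\to\infty$ when $n=4$. See [NX] for general $n$.
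* Bonk, Heinonen and Saksman [BHS] proved $\inf I_g>0$ when $a+b$ is small. Wang [W1] proved this when $a-b<1$, with a bound depending on the metric.
* Wang [W2, Theorem 1.1] proved $I_g(\Omega)\ge C(n,a,b)>0$ for even $n$, $a<1$ and $b<\infty$. The constant is not explicit and depends on $b$.
* Li and Xu [LX] treated the cases where $Q$ has one sign, by showing that the sectional curvature then has the same sign. For $Q\ge0$ they deduced $\inf I_g=1-a$ from Brendle's inequality [Bre]. For $Q\le0$ they deduced $\inf I_g=1$ from the Cartan–Hadamard conjecture. Proofs of that conjecture have since appeared in [CGW] for $n\le9$ and in [O1] for all $n$.

In addition, Chen, Gui and Zhang [CGZ] proved sharp Huber-type inequalities when the domain is the unit ball, under boundary conditions on the conformal factor.

The comparison theorems used in [LX] are not available for general sign-changing $Q$. To my knowledge, Wang's bound $C(n,a,b)$ has remained the best uniform bound in that case.

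### 1.2. New results

**Theorem 1.** *Let $n\ge3$, and let $g$ be a smooth normal metric on $\mathbb R^n$ with $a<1$. Every bounded set $\Omega$ of finite perimeter satisfies*

$$|\partial\Omega|_g^{\frac n{n-1}}\ \ge\ n\,s_{n-1}^{\frac1{n-1}}\,(1-a)\,|\Omega|_g. \tag{2}$$

*A set of positive volume gives equality if and only if $u$ is constant and $\Omega$ is a ball. For every prescribed pair $(a,b)\in[0,1)\times[0,\infty)$, the constant is optimal among complete normal metrics with these values of $a$ and $b$.*

Thus the best constant $C(n,a,b)$ in Wang's theorem is exactly $1-a$.

Neither smoothness nor finiteness of $b$ is needed. Call a signed Radon measure with Jordan decomposition $\mu=\mu^+-\mu^-$ *admissible* if

$$a:=\mu^+(\mathbb R^n)<1,\qquad \int\frac{d\mu^-(y)}{1+|y|}<\infty .$$

Its associated metric is $g=e^{2u}|dx|^2$, where

$$u(x)=C+\int\log\frac{1+|y|}{|x-y|}\,d\mu(y). \tag{3}$$

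Call $\mu$ *regular* on an open set if it has a locally bounded density there. In Theorem 1, the measure $\mu=c_n^{-1}Q\,dv_g$ is admissible and regular on $\mathbb R^n$, and (1) is (3) with a different constant. The measure $a\delta_p$ gives a constant multiple of the cone metric $|x-p|^{-2a}|dx|^2$.

**Theorem 2.** *Let $n\ge3$ and let $\mu$ be admissible. Then (2) holds for every bounded set $\Omega$ of finite perimeter.*

*Suppose also that $\Omega$ has positive volume and that $\mu$ is regular near $\overline{\partial^*\Omega}$. Then equality holds if and only if $\Omega$ is a Euclidean ball and $\mu=a\delta_p$, where $p$ is its center. The case $a=0$ is included.*

The proof works in higher codimension. For a $k$-dimensional integral current $W$ and a function $v$, write $\mathbf M_v(W)=\int e^{kv}d\|W\|$. This is the mass of $W$ in the metric $e^{2v}|dx|^2$. Closed varifolds are defined in §2.2 and include all smooth closed submanifolds. Mean curvature is normalized so that the unit sphere has $|H|=1$.

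**Theorem 3.** *Let $2\le m\le n-1$ and let $\mu$ be admissible.*

*(i) Let $\sigma$ be the weight measure of a closed $m$-varifold with Euclidean mean curvature $H$. If $\mu$ is regular near $\operatorname{spt}\sigma$, then*

$$\int|H_g|_g^m\,e^{mu}d\sigma=\int|H-\nabla^\perp u|^m\,d\sigma\ \ge\ (1-a)^m s_m .$$

*Round $m$-spheres centered at $p$ give equality when $\mu=a\delta_p$.*

*(ii) If $\mu$ is regular on $\mathbb R^n$, then every compactly supported integral $m$-cycle $T$ satisfies*

$$\inf_{\partial W=T}\mathbf M_u(W)\le c_*\,\mathbf M_u(T)^{\frac{m+1}m},\qquad c_*:=\frac1{(1-a)(m+1)s_m^{1/m}}. \tag{4}$$

*The infimum is over compactly supported integral currents.*

For $\mu=0$, (4) is Almgren's inequality [Alm]. For smooth complete normal metrics with $Q\le0$, it follows from [LX] and [O2]. For hypersurfaces in manifolds of nonnegative Ricci curvature, inequalities of type (i) are due to [AFM]. I do not claim that $c_*$ is optimal when $a>0$ and $m<n-1$.

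### 1.3. Method and credit

Deducing an isoperimetric inequality from a mean curvature bound on an extremal object goes back to Almgren [Alm] and Kleiner [Kle]. Obtaining that bound from a sharp $L^2$ Sobolev inequality on the boundary is the strategy of [O1]. This Sobolev inequality is due to Case and Mengesha [CM] for smooth Euclidean submanifolds, and to [O1, Theorem 3.1] for hypersurfaces of Cartan–Hadamard manifolds. We need it for varifolds and prove that version in §6. No result from these recent preprints is assumed.

The main new step is Proposition 6. We use a semi-inner product on vector fields along the submanifold, weighted by the conformal factor itself. For a suitable field $Z$, the conformal mean curvature $H-\nabla^\perp u$ equals $-(Z+\nabla u)$, and every pole $y$ off the submanifold satisfies

$$0\le\big(Z,\nabla\log|\cdot-y|\big)\le\|Z\|^2 .$$

The lower bound lets us discard $\mu^-$. The upper bound shows that $\mu^+$ costs at most the factor $1-a$.

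## 2. Preliminaries

### 2.1. Potentials

For $\varepsilon\ge0$ set

$$U^\pm_\varepsilon(x)=\int\log\frac{1+|y|}{\sqrt{|x-y|^2+\varepsilon^2}}\,d\mu^\pm(y),\qquad X_{y,\varepsilon}(x)=\frac{x-y}{|x-y|^2+\varepsilon^2}.$$

Put $u_{\varepsilon,\delta}=C+U^+_\varepsilon-U^-_\delta$, so that $u=u_{0,0}$.

For $x$ in a bounded set, the kernel and all its $x$-derivatives are $O(|y|^{-1})$ as $|y|\to\infty$. Hence $U^\pm_\varepsilon$ is smooth for $\varepsilon>0$, and

$$\nabla U_\varepsilon^\pm=-\int X_{y,\varepsilon}\,d\mu^\pm(y). \tag{5}$$

On an open set where $\mu$ is regular, $U_0^\pm$ is $C^1$, formula (5) holds with $\varepsilon=0$, and $\int|X_{y,0}|\,d|\mu|(y)$ is locally bounded.

As $\varepsilon\downarrow0$, we have $U^\pm_\varepsilon\uparrow U^\pm_0$. The sets $\{U_0^\pm=\infty\}$ have Hausdorff dimension zero, by Frostman's lemma and Fubini's theorem. So $u$ is defined $\mathcal H^{n-1}$-almost everywhere, and both sides of (2) make sense in $[0,\infty]$.

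### 2.2. Varifolds

Throughout, $2\le m\le n-1$. A *closed $m$-varifold* is a nonzero, compactly supported integral $m$-varifold, with weight $\sigma=\theta\,\mathcal H^m|_\Sigma$, for which there is $H\in L^\infty(\sigma;\mathbb R^n)$ such that

$$\int\operatorname{div}_\Sigma Y\,d\sigma=-m\int H\cdot Y\,d\sigma\qquad\text{for all }C^1\text{ fields }Y. \tag{6}$$

Functions and fields need only be defined near $\operatorname{spt}\sigma$. The superscripts $\top$ and $\perp$ denote the components tangent and normal to $\Sigma$. We use three standard facts about closed varifolds.

* **(V1)** $H^\top=0$ almost everywhere [Bra, §5.8].
* **(V2)** $\mathcal H^m(\operatorname{spt}\sigma)<\infty$, by the monotonicity formula [S1, §17]. In particular, $\operatorname{spt}\sigma$ is Lebesgue null.
* **(V3)** For nonnegative $\varphi\in C^1$,
$$\|\varphi\|_{L^{m/(m-1)}(\sigma)}\le C\int\big(|\nabla^\top\varphi|+|H|\varphi\big)\,d\sigma,$$
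where $C$ depends only on the dimensions. This is the Allard–Michael–Simon inequality; see [All], [MS], [S1, §18].

For $v\in C^1$, applying (6) to $e^{mv}Y$ gives

$$\int(\operatorname{div}_\Sigma Y+m\nabla v\cdot Y)\,e^{mv}d\sigma=-m\int(H-\nabla^\perp v)\cdot Y\,e^{mv}d\sigma. \tag{7}$$

The left side is the first variation of area in the metric $e^{2v}|dx|^2$. So the mean curvature in that metric has length $e^{-v}|H-\nabla^\perp v|$. This gives the identity in Theorem 3(i).

### 2.3. A weighted semi-inner product

Fix a closed $m$-varifold and a function $v\in C^1$. For bounded vector fields $Y_1,Y_2$ define

$$(Y_1,Y_2)_v=\int\Big(\frac{m-2}m\,Y_1^\top\cdot Y_2^\top+Y_1^\perp\cdot Y_2^\perp\Big)e^{(m-2)v}d\sigma .$$

This form is positive semidefinite. Write $\|\cdot\|_v$ for its seminorm, and set

$$Z_v=-H-\nabla^\top v .$$

Applying (6) to $e^{(m-2)v}Y$ and using (V1), we get

$$(Z_v,Y)_v=\frac1m\int(\operatorname{div}_\Sigma Y)\,e^{(m-2)v}d\sigma\qquad(Y\in C^1). \tag{8}$$

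Let $\psi_{y,\varepsilon}(x)=2\varepsilon/(|x-y|^2+\varepsilon^2)$.

**Lemma 4.** *Suppose that $\varepsilon>0$, or that $\varepsilon=0$ and $y\notin\operatorname{spt}\sigma$. Then*

$$(Z_v,X_{y,\varepsilon})_v=\|X_{y,\varepsilon}\|_v^2+\frac14\int\psi_{y,\varepsilon}^2\,e^{(m-2)v}d\sigma. \tag{9}$$

*Consequently,*

$$0\le(Z_v,X_{y,\varepsilon})_v\le\|Z_v\|_v^2, \tag{10}$$

$$\|Z_v\|_v^2=\int\psi_{y,\varepsilon}^2\,e^{(m-2)v}d\sigma+\|Z_v-2X_{y,\varepsilon}\|_v^2. \tag{11}$$

*Proof.* Drop the subscripts. Since $(|x-y|^2+\varepsilon^2)^{-1}=|X|^2+\psi^2/4$, we have

$$\frac1m\operatorname{div}_\Sigma X=\frac1{|x-y|^2+\varepsilon^2}-\frac2m|X^\top|^2=\frac{m-2}m|X^\top|^2+|X^\perp|^2+\frac{\psi^2}4 .$$

Now (8) gives (9). It follows that $\|X\|^2\le(Z,X)\le\|Z\|\,\|X\|$. Hence $\|X\|\le\|Z\|$, and (10) follows. Expanding $\|Z-2X\|^2$ and using (9) gives (11). ∎

Computations of this kind underlie Simon's monotonicity formula [S2] and Carron's Hardy inequality on submanifolds [Car]. Identity (11) is the Euclidean form of the completed square in [O1, §3].

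**Proposition 5 (sharp Sobolev inequality).** *For every closed $m$-varifold and every $v\in C^1$,*

$$\|Z_v\|_v^2\ \ge\ s_m^{2/m}\Big(\int e^{mv}d\sigma\Big)^{\frac{m-2}m}.$$

The proof is in §6 and is independent of §§3–5.

## 3. The Willmore inequality

**Proposition 6.** *Fix a closed $m$-varifold and an admissible $\mu$. Suppose one of the following holds:*

* *(A) $v=u_{\varepsilon,\delta}+\chi$, where $\varepsilon,\delta>0$ and $\chi$ is smooth and convex.*
* *(B) $v=u$, and $\mu$ is regular near $\operatorname{spt}\sigma$.*

*Then*

$$\int|H-\nabla^\perp v|^m\,d\sigma\ge(1-a)^ms_m. \tag{12}$$

*If equality holds in case (B), then either $\mu=0$, or $\mu=a\delta_p$ for a point $p$ such that $(x-p)^\top=0$ for $\sigma$-almost every $x$.*

*Proof.* In case (B) put $\varepsilon=\delta=0$ and $\chi=0$. In that case $|\mu|(\operatorname{spt}\sigma)=0$ by (V2). So in both cases Lemma 4 applies for $|\mu|$-almost every $y$.

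Use the semi-inner product with weight $v$. Write $Z=Z_v$, $M=\int e^{mv}d\sigma$, and

$$h=H-\nabla^\perp v=-(Z+\nabla v).$$

By (5) and Fubini's theorem,

$$(Z,-h)=\|Z\|^2-\int(Z,X_{y,\varepsilon})\,d\mu^+(y)+\int(Z,X_{y,\delta})\,d\mu^-(y)+(Z,\nabla\chi).$$

The last term is nonnegative by (8) and the convexity of $\chi$. Apply the upper bound in (10) to the $\mu^+$ integral and the lower bound to the $\mu^-$ integral. This gives

$$(1-a)\|Z\|^2\le(Z,-h)\le\|Z\|\,\|h\|. \tag{13}$$

By Proposition 5, $\|Z\|>0$. The field $h$ is normal, so Proposition 5, (13) and Hölder's inequality give

$$(1-a)^2s_m^{2/m}M^{\frac{m-2}m}\le(1-a)^2\|Z\|^2\le\int|h|^2e^{(m-2)v}d\sigma\le\Big(\int|h|^md\sigma\Big)^{\frac2m}M^{\frac{m-2}m}.$$

This proves (12).

Suppose equality holds in case (B), and write $X_y=X_{y,0}$. Then both inequalities in (13) are equalities. Therefore $(Z,X_y)=0$ for $\mu^-$-almost every $y$, and $(Z,X_y)=\|Z\|^2$ for $\mu^+$-almost every $y$. By (9), $(Z,X_y)=\|X_y\|^2$ for $y\notin\operatorname{spt}\sigma$. Also, (6) with $Y=x-y$ and (V1) give

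$$0<\sigma(\mathbb R^n)=-\int H\cdot(x-y)^\perp\,d\sigma. \tag{14}$$

If $(Z,X_y)=0$, then $(x-y)^\perp=0$ almost everywhere, contradicting (14). Hence $\mu^-=0$.

If $(Z,X_y)=\|Z\|^2$, then $\|Z-X_y\|=0$, so $-H=X_y^\perp$ almost everywhere. Substituting in (14) gives

$$\sigma(\mathbb R^n)=\int\frac{|(x-y)^\perp|^2}{|x-y|^2}\,d\sigma .$$

Thus $(x-y)^\top=0$ and $-H=X_y$ almost everywhere. This says that $y=x+H(x)/|H(x)|^2$ for almost every $x$, which can hold for at most one $y$. So $\mu^+$ is zero or a point mass at such a point. ∎

Case (B) is the inequality in Theorem 3(i). If $\mu=a\delta_p$, a round sphere centered at $p$ has $\nabla^\perp u=aH$, so it gives equality.

## 4. The isoperimetric and filling inequalities

We use the theory of integral currents as in [Fed]. Let $T$ be a compactly supported integral $m$-cycle and let $Y\in C_c^\infty(\mathbb R^n;\mathbb R^n)$. Put $\varphi_t(x)=x+tY(x)$. Let $W_t$ be the integral current swept out by $T$ under $\varphi_s$ as $s$ runs from $0$ to $t$. Then $\partial W_t=\varphi_{t\#}T-T$.

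**Lemma 7.** *Let $T\ne0$, let $v$ be $C^1$ near $\operatorname{spt}T$, and let $c>0$. Suppose that for every $Y$ and all sufficiently small $|t|$,*

$$c\,\mathbf M_v(T)^{\frac{m+1}m}\le c\,\mathbf M_v(\varphi_{t\#}T)^{\frac{m+1}m}+\mathbf M_v(W_t). \tag{15}$$

*Then the varifold of $T$, with weight $\sigma=\|T\|$, is closed, and*

$$\int|H-\nabla^\perp v|^md\sigma\le\big((m+1)c\big)^{-m}.$$

*Proof.* Put $M=\mathbf M_v(T)$ and $\Lambda=\big((m+1)cM^{1/m}\big)^{-1}$. The area formula gives

$$\mathbf M_v(W_t)\le|t|\int|Y|e^{(m+1)v}d\sigma+o(t),$$

$$\mathbf M_v(\varphi_{t\#}T)=M+t\int(\operatorname{div}_\Sigma Y+m\nabla v\cdot Y)\,e^{mv}d\sigma+o(t).$$

Using both signs of $t$ in (15), we obtain

$$\Big|\int(\operatorname{div}_\Sigma Y+m\nabla v\cdot Y)\,e^{mv}d\sigma\Big|\le m\Lambda\int|Y|e^{(m+1)v}d\sigma .$$

By approximation this holds for $C^1$ fields. Replacing $Y$ by $e^{-mv}Y$ gives

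$$\Big|\int(\operatorname{div}_\Sigma Y+m\nabla^\perp v\cdot Y)\,d\sigma\Big|\le m\Lambda\int|Y|e^{v}d\sigma .$$

By $L^1$–$L^\infty$ duality, (6) holds with a bounded $H$ satisfying $|H-\nabla^\perp v|\le\Lambda e^v$. Hence $\int|H-\nabla^\perp v|^md\sigma\le\Lambda^mM=((m+1)c)^{-m}$. ∎

**Proposition 8.** *Let $\varepsilon,\delta>0$, and let $T_0$ be an integral $m$-cycle supported in $\overline B_R$. Put $K=\overline B_{R+1}$. Then*

$$\inf\big\{\mathbf M_{u_{\varepsilon,\delta}}(W):\ \partial W=T_0,\ \operatorname{spt}W\subset K\big\}\le c_*\,\mathbf M_{u_{\varepsilon,\delta}}(T_0)^{\frac{m+1}m}.$$

*Proof.* **Step 1: a barrier.** Choose a smooth, convex, radial function $\chi\ge0$ that vanishes on $\overline B_R$ and has $\partial_r\chi>0$ outside $\overline B_R$. After multiplying $\chi$ by a large constant, the function $v=u_{\varepsilon,\delta}+\chi$ satisfies $\partial_rv\ge0$ for $R+1\le|x|\le R+2$.

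Let $\Pi$ be the nearest point projection onto $K$. It is 1-Lipschitz, and $v\circ\Pi\le v$ on $\overline B_{R+2}$. Therefore

$$\mathbf M_v(\Pi_\#W)\le\mathbf M_v(W) \tag{16}$$

for integral currents $W$ of any dimension supported in $\overline B_{R+2}$.

**Step 2: an extremal cycle.** For integral $m$-cycles $T$ supported in $K$, define

$$\mathcal F(T)=\inf\{\mathbf M_v(W):\ \partial W=T,\ \operatorname{spt}W\subset K\}.$$

The cone construction gives $\mathcal F(T)\le C\,\mathbf M_v(T)$, with $C$ independent of $T$. Also $|\mathcal F(T)-\mathcal F(T')|\le\mathcal F(T-T')$. If $T-T'=T''+\partial W$ with $T''$ and $W$ integral and supported in $K$, then $T''$ is a cycle, and

$$\mathcal F(T-T')\le C\,\mathbf M_v(T'')+\mathbf M_v(W).$$

So $\mathcal F$ is continuous under integral flat convergence in $K$.

Fix $c>c_*$ and set

$$J(T)=\mathcal F(T)-c\,\mathbf M_v(T)^{\frac{m+1}m}.$$

Suppose that $\sup J>0$. The linear bound on $\mathcal F$ shows that this supremum is finite and that a maximizing sequence has bounded mass. By the Federer–Fleming compactness theorem [Fed, 4.2.17], a subsequence converges in the integral flat norm in $K$. Since $\mathcal F$ is continuous and $\mathbf M_v$ is lower semicontinuous, the limit $T$ maximizes $J$. It is nonzero because $J(T)>0$.

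**Step 3: variation.** For small $|t|$, the cycle $T_t=\Pi_\#\varphi_{t\#}T$ is supported in $K$, and $\partial\,\Pi_\#W_t=T_t-T$. By (16),

$$\mathcal F(T_t)\ge\mathcal F(T)-\mathbf M_v(W_t),\qquad \mathbf M_v(T_t)\le\mathbf M_v(\varphi_{t\#}T).$$

So $J(T_t)\le J(T)$ implies (15). Lemma 7 and Proposition 6(A) now give

$$(1-a)^ms_m\le\big((m+1)c\big)^{-m}.$$

This means $c\le c_*$, a contradiction.

Hence $J(T_0)\le0$ for every $c>c_*$. The proposition follows because $v\ge u_{\varepsilon,\delta}$ everywhere, with equality on $\operatorname{spt}T_0$. ∎

**Proof of Theorem 3(ii).** If $\mu$ is regular on $\mathbb R^n$, then $U_0^\pm$ are continuous. By Dini's theorem applied to each of $U^\pm_\varepsilon$, we have $u_{\varepsilon,\varepsilon}\to u$ uniformly on $K$. Since $K$ does not depend on $\varepsilon$, Proposition 8 passes to the limit. ∎

**Proof of (2) for admissible $\mu$.** Take $m=n-1$ and $T_0=\partial[\![\Omega]\!]$. By the constancy theorem, $[\![\Omega]\!]$ is the only compactly supported filling of $T_0$. Proposition 8 therefore gives

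$$n\,s_{n-1}^{\frac1{n-1}}(1-a)\int_\Omega e^{nu_{\varepsilon,\delta}}dx\le\Big(\int_{\partial^*\Omega}e^{(n-1)u_{\varepsilon,\delta}}d\mathcal H^{n-1}\Big)^{\frac n{n-1}}.$$

First let $\delta\downarrow0$ with $\varepsilon$ fixed. The integrands decrease and are bounded, so dominated convergence applies. Then let $\varepsilon\downarrow0$. The integrands increase, so monotone convergence gives (2). ∎

## 5. Equality and optimality

**Equality.** For the metric $|x-p|^{-2a}|dx|^2$ we have

$$|\partial B_R(p)|_g=s_{n-1}R^{(n-1)(1-a)},\qquad |B_R(p)|_g=\frac{s_{n-1}R^{n(1-a)}}{n(1-a)}.$$

So balls centered at $p$ give equality in (2).

Conversely, let $\Omega$ have positive volume and give equality, with $\mu$ regular near $\overline{\partial^*\Omega}$. Take $m=n-1$ and $T=\partial[\![\Omega]\!]$. For small $|t|$ we have $W_t=[\![\varphi_t\Omega]\!]-[\![\Omega]\!]$, so

$$|\Omega|_g\le|\varphi_t\Omega|_g+\mathbf M_u(W_t).$$

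Use equality in (2) for $\Omega$ and the inequality (2) for $\varphi_t\Omega$. This yields (15) with $v=u$ and $c=c_*$. By Lemma 7, the varifold of $T$ is closed and gives equality in Proposition 6(B).

If $\mu=0$, then $u$ is constant, and $\Omega$ is a ball by the equality case of the Euclidean isoperimetric inequality.

Otherwise $\mu=a\delta_p$, and the normal to $\partial^*\Omega$ is almost everywhere parallel to $x-p$. The distributional derivative of $\mathbf 1_\Omega$ along every rotation field about $p$ then vanishes. So $\Omega$ is rotationally symmetric about $p$.

Let $R$ be the least radius such that $\Omega\subset B_R(p)$ up to a null set. The radial profile of $\mathbf 1_\Omega$ has locally finitely many jumps in $(0,\infty)$, and one of them is at $R$. Hence

$$|\partial\Omega|_g\ge|\partial B_R(p)|_g,\qquad |\Omega|_g\le|B_R(p)|_g .$$

Both sets give equality in (2), so their volumes agree and $\Omega=B_R(p)$. This completes the proof of Theorem 2.

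In Theorem 1 the measure $\mu$ has no atoms. Equality there thus forces $\mu=0$, as claimed.

**Optimality.** Fix $a\in[0,1)$ and $b\in[0,\infty)$. Choose $0\le\zeta\in C_c^\infty(B_1)$ with $\int\zeta=1$. For $|z|>2$ let

$$\mu_z=\big(a\,\zeta(y)-b\,\zeta(y-z)\big)\,dy .$$

Define $g_z$ by (3) with $C=0$. This metric is smooth and normal, and has the prescribed values of $a$ and $b$. It is complete because its potential is $(b-a)\log|x|+O(1)$ at infinity.

Let $g_\infty$ be the metric associated in the same way with $a\zeta\,dy$. Its potential is $-a\log|x|+\text{const}+o(1)$ at infinity, so $I_{g_\infty}(B_R)\to1-a$ as $R\to\infty$. For fixed $R$, the contribution of the negative bump to (3) tends to zero uniformly on $\overline B_R$ as $|z|\to\infty$. Therefore

$$\lim_{R\to\infty}\ \lim_{|z|\to\infty}I_{g_z}(B_R)=1-a .$$

This completes the proof of Theorem 1, given Proposition 5. ∎

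## 6. Proof of Proposition 5

Suppose first that $m=2$. By (11), $\|Z_v\|_v^2\ge\int\psi_{y,\tau}^2\,d\sigma$ for all $y$ and all $\tau>0$. Choose $y$ where the varifold has an approximate tangent plane of multiplicity at least one. Letting $\tau\downarrow0$ gives

$$\|Z_v\|_v^2\ge\int_{\mathbb R^2}\frac{4\,dx}{(1+|x|^2)^2}=4\pi=s_2 .$$

From now on let $m\ge3$. We use conformal balancing and second variation, as in [Her], [LY], [FL] and [O1]. We apply them to a minimizing sequence, so that no regularity of the varifold and no extremal function are needed.

### 6.1. Two lemmas

For $y\in\mathbb R^n$ and $\tau>0$, the inverse stereographic projection

$$\Phi_{y,\tau}(x)=\frac{\big(2\tau(x-y),\ |x-y|^2-\tau^2\big)}{|x-y|^2+\tau^2}\in\mathbb S^n$$

pulls the round metric back to $\psi_{y,\tau}^2|dx|^2$.

**Lemma 9 (Hersch).** *If $\beta$ is a compactly supported probability measure on $\mathbb R^n$ without atoms, then $\int\Phi_{y,\tau}\,d\beta=0$ for some $(y,\tau)$.*

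*Proof.* Let

$$L(y,\tau)=\int\log\frac{|x-y|^2+\tau^2}{\tau}\,d\beta(x).$$

The integrand is at least $\frac12\log(|x-y|^2+\tau^2)$, so $L\to\infty$ as $|y|+\tau\to\infty$. Choose $r>0$ such that every ball of radius $r$ has measure at most $\frac14$. For $\tau<r$ we then have $L\ge\frac14\log\tau+\frac34\log(r^2/\tau)$, which tends to $\infty$ as $\tau\downarrow0$. So $L$ attains a minimum. At that point $0=\tau\nabla L=-\int\Phi_{y,\tau}\,d\beta$. ∎

The next lemma is a perturbed form of the monotonicity formula on the sphere. In the rest of this section, $B_r(p)$ denotes a closed geodesic ball in $\mathbb S^n$.

**Lemma 10.** *Let $\nu$ and $\xi$ be finite measures on $\mathbb S^n$, and let $P$ be a measurable field of tangent $m$-planes. Assume that*

$$\Big|\int\operatorname{div}_PY\,d\nu\Big|\le\int|Y|\,d\xi\qquad\text{for all }C^1\text{ tangent fields }Y. \tag{17}$$

*Let $p$ be a point where $\Theta=\lim_{r\to0}\nu(B_r(p))/(\omega_mr^m)$ exists. Suppose that for some $\eta\in(0,\frac12]$,*

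$$\xi(B_r(p))\le\eta\,\nu(B_r(p))\qquad\text{for all }r>0. \tag{18}$$

*Then $s_m\Theta\le(1+C_m\eta)\,\nu(\mathbb S^n)$, where $C_m$ depends only on $m$.*

*Proof.* Let $\rho=\operatorname{dist}(p,\cdot)$. Constants $C$ in this proof depend only on $m$. By (18) and the layer cake formula,

$$\int k(\rho)\,d\xi\le\eta\int k(\rho)\,d\nu \tag{19}$$

for every continuous nonincreasing function $k\ge0$.

*First test field.* For $\delta>0$ put $\ell=\delta+1-\cos\rho$, $k=\ell^{-(m-1)/2}$ and $Y=-k\nabla\cos\rho$. The Hessian of $\cos\rho$ is $-\cos\rho$ times the metric, and $|\nabla\cos\rho|^2\le2\ell$. Hence

$$\operatorname{div}_PY=k\Big(m\cos\rho-\frac{m-1}{2}\,\frac{|\nabla^P\cos\rho|^2}{\ell}\Big)\ge k\big(1-m(1-\cos\rho)\big)\ge\tfrac34k-C .$$

The last step uses that $k\le(4m)^{(m-1)/2}$ wherever $m(1-\cos\rho)\ge\frac14$. Since $|Y|\le k$, (17) and (19) give $\frac14\int k\,d\nu\le C\nu(\mathbb S^n)$. Letting $\delta\downarrow0$, we obtain

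$$\int\rho^{1-m}d\nu\le C\,\nu(\mathbb S^n). \tag{20}$$

*Second test field.* Put

$$\gamma(\rho)=(\sin\rho)^{1-m}\int_\rho^\pi\sin^{m-1}t\,dt .$$

Then $0\le\gamma\le C\rho^{1-m}$ and $\gamma'+(m-1)\gamma\cot\rho=-1$. The field $-\gamma\nabla\rho$ is smooth on $\mathbb S^n\setminus\{p\}$.

We also have $-m\gamma\cot\rho\le1$. This is clear for $\rho\le\pi/2$. For $\rho=\pi-s$ with $0<s<\pi/2$, it follows from

$$m\cos s\int_0^s\sin^{m-1}t\,dt\le m\int_0^s\cos t\,\sin^{m-1}t\,dt=\sin^ms .$$

With $\kappa=|\nabla^P\rho|^2\in[0,1]$, we conclude that

$$\operatorname{div}_P(-\gamma\nabla\rho)=-\gamma'\kappa-(m-\kappa)\gamma\cot\rho=\kappa+(1-\kappa)(-m\gamma\cot\rho)\le1 .$$

Choose $r\in(0,\pi/2)$ with $\nu\{\rho=r\}=0$. Define $Y=-\gamma\nabla\rho$ for $\rho\ge r$, and $Y=\frac{\gamma(r)}{\sin r}\nabla\cos\rho$ for $\rho\le r$. This field is Lipschitz, and it is smooth off $\{\rho=r\}$. Rounding the corner of its radial profile shows that (17) applies to it.

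For $\rho<r$ we have $\operatorname{div}_PY\le-m\gamma(r)\cot r$. Everywhere, $|Y|\le C\max(\rho,r)^{1-m}$. So (17), (19) and (20) give

$$m\gamma(r)\cot r\;\nu(B_r(p))\le\nu(\mathbb S^n)+\int|Y|\,d\xi\le(1+C\eta)\,\nu(\mathbb S^n).$$

As $r\to0$, the left side tends to $\Theta\, m\omega_m\int_0^\pi\sin^{m-1}t\,dt=s_m\Theta$. ∎

### 6.2. Completion of the proof

Put $q=\frac{2m}{m-2}$ and

$$E(f)=\int\Big(\frac4{m(m-2)}|\nabla^\top f|^2+|H|^2f^2\Big)d\sigma .$$

For $f=e^{(m-2)v/2}$ we have $E(f)=\|Z_v\|_v^2$ and $f^q=e^{mv}$. Let $S\ge0$ be the infimum of $E(f)/\|f\|_{L^q(\sigma)}^2$ over positive $C^1$ functions. We must show that $S\ge s_m^{2/m}$.

Choose $f_j=e^{(m-2)v_j/2}$ with $\|f_j\|_q=1$ and $E(f_j)\to S$. By Lemma 9, there are $(y_j,\tau_j)$ such that $\Phi_j=\Phi_{y_j,\tau_j}$ satisfies $\int\Phi_jf_j^q\,d\sigma=0$. Write $\psi_j=\psi_{y_j,\tau_j}$ and $X_j=X_{y_j,\tau_j}$. By (11),

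$$E(f_j)=A_j+D_j,\qquad A_j=\int\psi_j^2f_j^2\,d\sigma,\qquad D_j=\|Z_{v_j}-2X_j\|_{v_j}^2\ge0 .$$

**Step 1: $A_j\to S$ and $D_j\to0$.** The coordinates of $\Phi_j$ satisfy $\sum_i(\Phi_j^i)^2=1$ and $\sum_i|\nabla^\top\Phi_j^i|^2=m\psi_j^2$. Since $q-2=\frac4{m-2}$, this gives

$$\sum_{i=1}^{n+1}E(f_j\Phi_j^i)=E(f_j)+(q-2)A_j .$$

For $0<t\le\frac12$, the functions $f_j(1\pm t\Phi_j^i)$ are positive. Balancing and Taylor's formula give

$$\|f_j(1\pm t\Phi_j^i)\|_q^2=1+(q-1)t^2\int(\Phi_j^i)^2f_j^q\,d\sigma+O(t^3).$$

The error is uniform in $j$, because $|\Phi_j^i|\le1$ and $f_j^q\sigma$ is a probability measure. Apply the definition of $S$ to these functions, average over the two signs, and sum over $i$:

$$(n+1)E(f_j)+t^2\big(E(f_j)+(q-2)A_j\big)\ge S\big(n+1+(q-1)t^2-Ct^3\big).$$

Let $j\to\infty$, divide by $t^2$, and let $t\downarrow0$. We obtain $\liminf A_j\ge S$. Since $A_j+D_j\to S$ and $D_j\ge0$, the claim follows.

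**Step 2: transfer to the sphere.** Push the varifold forward by $\Phi_j$. The result is an integral varifold in $\mathbb S^n$ with weight $\sigma_j=(\Phi_j)_*(\psi_j^m\sigma)$. Note that $\nabla\log\psi_j=-2X_j$. By (7), the new varifold has bounded mean curvature $H_j$ in $\mathbb S^n$, with

$$|H_j|\circ\Phi_j=\psi_j^{-1}|H+2X_j^\perp| .$$

As a varifold in $\mathbb R^{n+1}$ it is closed, with mean curvature $H_j(z)-z$.

Define $F_j$ near $\operatorname{spt}\sigma_j$ by $F_j\circ\Phi_j=f_j\psi_j^{-(m-2)/2}$. Then

$$|\nabla^\top\log F_j|\circ\Phi_j=\tfrac{m-2}2\,\psi_j^{-1}|\nabla^\top v_j+2X_j^\top| .$$

Changing variables gives

$$\int F_j^q\,d\sigma_j=1,\qquad\int F_j^2\,d\sigma_j=A_j,\qquad\int\Big(\frac{4|\nabla^\top F_j|^2}{m(m-2)}+|H_j|^2F_j^2\Big)d\sigma_j=D_j .$$

Set

$$\nu_j=F_j^2\,\sigma_j,\qquad\xi_j=\big(2F_j|\nabla^\top F_j|+m|H_j|F_j^2\big)\sigma_j .$$

The first variation formula, applied to $F_j^2Y$, shows that $\nu_j$ and $\xi_j$ satisfy (17), with $P$ the tangent plane of the varifold. We have $\nu_j(\mathbb S^n)=A_j$, and the Cauchy–Schwarz inequality gives

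$$\xi_j(\mathbb S^n)\le C\sqrt{A_jD_j}\to0 .$$

**Step 3: truncation.** Fix $\lambda>0$ with $s_m\lambda^2>S$. Choose $\eta\in(0,\frac12]$ with $(1+C_m\eta)S<s_m\lambda^2$. For large $j$ we then have $(1+C_m\eta)A_j<s_m\lambda^2$.

Since the varifold is integral, the density of $\nu_j$ exists and is at least $F_j(p)^2$ at $\nu_j$-almost every $p$. By Lemma 10, condition (18) must fail at $\nu_j$-almost every point of $\{F_j>\lambda\}$. Each such point is therefore the center of a ball $B$ with $\nu_j(B)<\eta^{-1}\xi_j(B)$. The Besicovitch covering theorem gives

$$\nu_j\{F_j>\lambda\}\le C(n)\,\eta^{-1}\,\xi_j(\mathbb S^n)\to0. \tag{21}$$

Let $G_j=(F_j-\lambda)_+$. Apply (V3) in $\mathbb R^{n+1}$ to the $C^1$ function $G_j^{1+q/2}$, noting that $(1+\frac q2)\frac m{m-1}=q$. With norms taken in $L^q(\sigma_j)$, we get

$$\begin{aligned}\|G_j\|_q^{1+q/2}&\le C\int_{\{F_j>\lambda\}}G_j^{q/2}\big(|\nabla^\top F_j|+(1+|H_j|)F_j\big)\,d\sigma_j\\&\le C\,\|G_j\|_q^{q/2}\,\big(D_j+\nu_j\{F_j>\lambda\}\big)^{1/2}.\end{aligned}$$

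The constants do not depend on $j$. By Step 1 and (21), $\|G_j\|_q\to0$. Finally,

$$1=\|F_j\|_q\le\|\min(F_j,\lambda)\|_q+\|G_j\|_q\le(\lambda^{q-2}A_j)^{1/q}+o(1).$$

Hence $\lambda^{q-2}S\ge1$. Letting $\lambda^2\downarrow S/s_m$ gives $S^{q/2}\ge s_m^{(q-2)/2}$, that is, $S\ge s_m^{2/m}$. This proves Proposition 5, and with it Theorems 1–3. ∎

## References

[AFM] V. Agostiniani, M. Fogagnolo, L. Mazzieri, *Sharp geometric inequalities for closed hypersurfaces in manifolds with nonnegative Ricci curvature*, Invent. Math. 222 (2020).

[All] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

[Alm] F. Almgren, *Optimal isoperimetric inequalities*, Indiana Univ. Math. J. 35 (1986).

[BHS] M. Bonk, J. Heinonen, E. Saksman, *Logarithmic potentials, quasiconformal flows, and Q-curvature*, Duke Math. J. 142 (2008).

[Bra] K. Brakke, *The Motion of a Surface by Its Mean Curvature*, Princeton University Press, 1978.

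[Bre] S. Brendle, *Sobolev inequalities in manifolds with nonnegative curvature*, Comm. Pure Appl. Math. 76 (2023).

[Car] G. Carron, *Inégalités de Hardy sur les variétés riemanniennes non-compactes*, J. Math. Pures Appl. 76 (1997).

[CGW] S. Chen, M. Ghomi, P. Wang, *The isoperimetric inequality and CMC hypersurfaces in Cartan–Hadamard manifolds*, arXiv:2609.20517.

[CGZ] Z. Chen, C. Gui, S. Zhang, *Sharp weighted Carleman and Huber isoperimetric inequalities on the unit ball in higher dimensions*, arXiv:2607.18782.

[CM] J. S. Case, D. Mengesha, *The sharp $L^2$-Michael–Simon inequality*, arXiv:2610.12309.

[CQY] S.-Y. A. Chang, J. Qing, P. Yang, *On the Chern–Gauss–Bonnet integral for conformal metrics on $\mathbb R^4$*, Duke Math. J. 103 (2000).

[Fed] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[Fia] F. Fiala, *Le problème des isopérimètres sur les surfaces ouvertes à courbure positive*, Comment. Math. Helv. 13 (1940/41).

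[FL] R. L. Frank, E. H. Lieb, *A new, rearrangement-free proof of the sharp Hardy–Littlewood–Sobolev inequality*, in Spectral Theory, Function Spaces and Inequalities, Birkhäuser, 2012.

[Her] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).

[Hub] A. Huber, *On the isoperimetric inequality on surfaces of variable Gaussian curvature*, Ann. of Math. 60 (1954).

[Kle] B. Kleiner, *An isoperimetric comparison theorem*, Invent. Math. 108 (1992).

[LX] M. Li, X. Xu, *A sharp isoperimetric inequality and the top order Q-curvature*, arXiv:2607.06951.

[LY] P. Li, S.-T. Yau, *A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces*, Invent. Math. 69 (1982).

[MS] J. H. Michael, L. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973).

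[NX] C. B. Ndiaye, J. Xiao, *An upper bound of the total Q-curvature and its isoperimetric deficit for higher-dimensional conformal Euclidean metrics*, arXiv:0712.1754.

[O1] OpenAI, *Generalized Cartan–Hadamard isoperimetry and Euclidean equality rigidity*, preprint, 2026, github.com/openai/math.

[O2] OpenAI, *Sharp integral fillings in CAT(0) spaces*, preprint, 2026, github.com/openai/math.

[S1] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.

[S2] L. Simon, *Existence of surfaces minimizing the Willmore functional*, Comm. Anal. Geom. 1 (1993).

[W1] Y. Wang, *Isoperimetric inequality, finite total Q-curvature and quasiconformal map*, arXiv:1004.0271.

[W2] Y. Wang, *Isoperimetric inequality, Q-curvature and $A_p$ weights*, arXiv:1306.1841.
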